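# On real numbers whose powers stay in a very short interval modulo 1

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification:* 11J71, 11K16, 11R06.

**Abstract.** We prove that if all the powers of a large real number $\alpha$ lie, modulo 1, in an interval of length $\alpha^{-1-1500/\log\log\alpha}$, then $\alpha$ is an integer. By a theorem of Vijayaraghavan, the exponent $-1$ is best possible. This determines the critical exponent in a question of Bugeaud and Moshchevitin. More generally, when $\xi$ is a fixed non-zero rational function of $\alpha$ with rational coefficients, we show that the bound of order $\alpha^{-2}$ for $\Vert\xi\alpha^n\Vert$ in Pisot's algebraicity criterion can be replaced by $\alpha^{-1-o(1)}$.

## 1. Introduction

We write $\{\cdot\}$ for the fractional part and $\Vert\cdot\Vert$ for the distance to the nearest integer. Let $\alpha>1$ be an algebraic integer whose other conjugates lie in the closed unit disc. It is called a Pisot number if none of them has modulus 1, and a Salem number otherwise. In the first case $\Vert\alpha^n\Vert$ tends to $0$. In the second case $(\alpha^n)_{n\ge1}$ is dense modulo 1, as shown by Pisot and Salem [8].

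In 1946, Pisot [7] proved that a geometric progression can stay very close to the integers only if its ratio is of one of these two kinds.

**Theorem P.** *Let $\alpha>1$ and $\xi\ge1$ be real numbers such that*
$$\Vert\xi\alpha^n\Vert\le\frac1{2e\alpha(\alpha+1)(1+\log\xi)},\qquad n\ge0.$$
*Then $\alpha$ is a Pisot or a Salem number.*

Cantor [3], and Decomps-Guilloux and Grandet-Hugot [5], improved the dependence on $\xi$, essentially replacing $\log\xi$ by its square root. The order $\alpha^{-2}$ cannot be improved: Boyd [1] constructed arbitrarily large transcendental $\alpha$ such that $\sup_n\Vert\xi\alpha^n\Vert=O(\alpha^{-2})$ for a suitable $\xi$.

Boyd's construction adjusts both $\xi$ and $\alpha$. When $\xi$ is prescribed, nested intervals only reach the order $\alpha^{-1}$, as in the following result of Vijayaraghavan [11].

**Theorem V.** *Let $H\ge3$ be an integer and let $I\subset[0,1]$ be an interval of length greater than $2/H$. Then some $\alpha$ in $(H,H+1)$ satisfies $\{\alpha^n\}\in I$ for all $n\ge1$.*

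Bugeaud and Moshchevitin [2] asked whether, for a given $\varepsilon>0$, there are arbitrarily large non-Pisot numbers $\alpha$ for which all the $\{\alpha^n\}$, $n\ge1$, belong to an interval of length $\varepsilon/\alpha$. For small $\varepsilon$ there are at most countably many such $\alpha$ (see [10] for results of this type), and the difficulty is to exclude each of them. The refinements of Theorem P, applied with $\xi=\alpha(\alpha-1)$, do this for intervals of length about $\alpha^{-2}(\log\alpha)^{-1/2}$. To our knowledge, the problem was open for every length $\alpha^{-\theta}$ with $1<\theta<2$.

The aim of this note is to settle the whole of this range.

## 2. Main results

The length $L(Q)$ of a polynomial $Q$ is the sum of the moduli of its coefficients.

**Theorem 1.** *There is an effectively computable absolute constant $\alpha_0$ with the following property. Let $\alpha>\alpha_0$ be a real number, and let $Q$ be a non-zero integer polynomial whose degree and length are at most $\exp((\log\alpha)^{1/3})$. If*
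$$\Vert Q(\alpha)\alpha^n\Vert\le\alpha^{-1-1500/\log\log\alpha},\qquad n\ge0,$$
*then $\alpha$ is a Pisot or a Salem number.*

For the question of [2], this has the following consequence.

**Theorem 2.** *Let $\alpha>\alpha_0$, and let $n_0$ be an integer with $1\le n_0\le\exp((\log\alpha)^{1/3})-1$. Assume that all the powers $\alpha^n$, $n\ge n_0$, lie modulo 1 in an interval of length $\alpha^{-1-1500/\log\log\alpha}$. Then $\alpha$ is a Pisot number. If $n_0=1$, then $\alpha$ is an integer.*

Theorems 2 and V together give
$$\inf_{H<\alpha<H+1}\Bigl(\sup_{n\ge1}\{\alpha^n\}-\inf_{n\ge1}\{\alpha^n\}\Bigr)=H^{-1+o(1)}\qquad\text{as }H\to\infty.$$
Thus the question of [2] has a negative answer when $\varepsilon$ is replaced by $\alpha^{-1500/\log\log\alpha}$. The case of a constant $\varepsilon$ remains open.

The next statement shows that the critical exponent is the same whenever $\xi$ depends rationally on $\alpha$. Its second part is a variant of Vijayaraghavan's construction, included to show that the first part is sharp.

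**Theorem 3.** *Let $\xi(x)$ be a non-zero rational function with rational coefficients.*

*(i) Let $\gamma>0$, and let $k,n_0$ be non-negative integers. Let $\alpha$ be sufficiently large in terms of $\xi,\gamma,k,n_0$. If some real polynomial $q$ of degree at most $k$ satisfies*
$$\Vert\xi(\alpha)\alpha^n-q(n)\Vert\le\alpha^{-1-\gamma},\qquad n\ge n_0,$$
*then $\alpha$ is a Pisot or a Salem number.*

*(ii) There are an integer $n_0$ and arbitrarily large transcendental numbers $\alpha$ such that $\Vert\xi(\alpha)\alpha^n\Vert\le2/\alpha$ for all $n\ge n_0$.*

Theorem P is proved by a method going back to Thue: the box principle produces a linear recurrence for the integers nearest to $\xi\alpha^n$. That method does not use any relation between $\xi$ and $\alpha$, so Boyd's examples prevent it from going beyond $\alpha^{-2}$.

Our starting point is that, for $\xi=Q(\alpha)$, the generating function of these integers has the form $Qg'/g$, where $g$ has a *simple* zero at $\alpha$. All the functions $Q^jg^{(j)}/g$ then have integer coefficients and at most a simple pole at $\alpha$. Applied to this larger family, the box principle produces an approximate linear differential equation for $g$. We use only derivatives whose orders are powers of 2, which forces the solutions of the equation to grow slowly. We can then cross the unit circle and use a finite form of the rationality argument of Carlson [4] and Pólya [9].

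The method does not seem to apply to irrational multipliers.

**Question.** *Does Theorem 3 (i) hold when $\xi$ is a fixed irrational algebraic number?*

Below, the coefficients and the polynomial part of a function always refer to its Laurent expansion at infinity.

## 3. Proof of Theorem 1

Let $d$ be the degree of $Q$, and put
$$M=\exp\bigl((\log\alpha)^{1/3}\bigr),\quad m=\Bigl\lfloor\frac{\log\log\alpha}{2\log2}\Bigr\rfloor,\quad s=2^m\lceil M\rceil,\quad B=\alpha^{2/m},\quad\delta=\alpha^{-1}B^{-500}.$$
Then $2^m\le(\log\alpha)^{1/2}$ and $s\le M^2$. For any fixed $c$ and all sufficiently large $\alpha$, we have
$$(\log\alpha)^c\le M,\qquad M^c\le B^{1/2^m},\qquad B^c\le\alpha.\tag{3.1}$$
We use (3.1), with absolute values of $c$, without further mention.

Since $m\ge\frac23\log\log\alpha$, the hypothesis provides integers $a_n$ with
$$a_n=Q(\alpha)\alpha^n+\varepsilon_n,\qquad|\varepsilon_n|\le\delta,\qquad n\ge0.$$
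Note that $|Q(\alpha)|\ge1/2$. Note also that a polynomial $P$ of degree at most $2s$ satisfies $|P(x)|\le2L(P)$ for $|x|\le1+2M^{-4}$.

*1. Functions with a simple pole.*

Choose a real polynomial $r$ of degree less than $d$, with coefficients in $[-1/2,1/2]$, such that $r(x)+(Q(x)-Q(\alpha))/(x-\alpha)$ lies in $\mathbf Z[x]$. For $|x|>1$, set
$$E(x)=\sum_{n\ge0}\varepsilon_nx^{-n-1},\qquad U=r+E,\qquad f=\frac{Q}{x-\alpha}+U.$$
The function $U$ is holomorphic in $|x|>1$. The coefficients of $f$ are integers, and that of $x^{-n-1}$ is $a_n$. Define
$$f_0=1,\qquad f_{j+1}=Qf_j'+(f-jQ')f_j.\tag{3.2}$$
Then $f_j$ has integer coefficients and is $O(|x|^{jd})$ at infinity. If $f=Qg'/g$ on a disc, then $f_j=Q^jg^{(j)}/g$ there, by induction.

Define $U_j$ and $r_j$ by (3.2), with $f$ replaced by $U$ and by $r$, respectively. On a small disc avoiding the zeros of $Q$, write $U=Qu'/u$. Then $f=Qg'/g$ with $g=(x-\alpha)u$, and Leibniz's rule gives
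$$(x-\alpha)f_j=(x-\alpha)U_j+jQU_{j-1},\qquad j\ge1.\tag{3.3}$$
This identity extends to $|x|>1$. In particular, $(x-\alpha)f_j$ is holomorphic in that domain.

**Lemma 1.** *Let $M^4\le N\le\alpha$ and $0\le j\le2^m$. On the circle $|x|=1+1/N$ we have*
$$|U_j-r_j|\le\delta N^{2j}.\tag{3.4}$$
*If moreover $\delta N^{2j}\le1$, then on the same circle*
$$|f_j|\le4M^{3j}.\tag{3.5}$$

*Proof.* By induction, $r_j$ is a polynomial of degree at most $jd\le s$ and of length at most $M^{3j}$. The differences $V_j=U_j-r_j$ satisfy $V_0=0$ and
$$V_{j+1}=QV_j'+(U-jQ')V_j+Er_j.$$
Let $v_j$ be the maximum of $|V_j|$ on the annulus
$$\bigl||x|-1-1/N\bigr|\le\frac{1-j2^{-m}}{2N}.$$
On these annuli we have $|E|\le2N\delta\le2$ and $|r_j|\le2M^{3j}$. For $j<2^m$, Cauchy's inequality gives
$$v_{j+1}\le\bigl(2^{m+2}MN+M+2+2^{m+1}M^2\bigr)v_j+4N\delta M^{3j}\le\tfrac12N^2v_j+\tfrac12\delta N^{2j+2}.$$
This proves (3.4). If $\delta N^{2j}\le1$, then $|U_i|\le3M^{3i}$ on the circle for $i\le j$, and (3.5) follows from (3.3). $\square$

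*2. An auxiliary differential equation.*

Let $\mathcal J=\{1,2,4,\ldots,2^{m-1}\}$. For $j\in\mathcal J$ we have $jd\le s/2$. By (3.5), the function $(x-\alpha)f_j$ is bounded by $\alpha B$ on $|x|=1+M^{-4}$. The maximum principle, applied to $x^{-jd-1}(x-\alpha)f_j$ outside this circle, gives $|f_j|\le B(2\alpha)^{jd+1}$ on $|x|=2\alpha$. Hence, for $0\le i<s$, the coefficient of $x^{-1}$ in $x^if_j$ is an integer of modulus at most $B(2\alpha)^{3s/2+1}$.

There are more than $B^{ms}=\alpha^{2s}$ ways to combine these $ms$ functions with integer coefficients in $[0,B]$, whereas
$$2msB^2(2\alpha)^{3s/2+1}+1<\alpha^{2s}.$$
By the box principle, there are integer polynomials $P_j$, $j\in\mathcal J$, not all zero, of degree less than $s$ and with coefficients in $[-B,B]$, such that the coefficient of $x^{-1}$ vanishes in
$$W^*=\sum_{j\in\mathcal J}P_jf_j.$$
Let $J$ be the largest index with $P_J\ne0$. Let $-P_0\in\mathbf Z[x]$ be the polynomial part of $W^*$, and put $P_j=0$ for positive $j\notin\mathcal J$. Then
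$$P_j=0\qquad\text{for }J/2<j<J.\tag{3.6}$$
From now on,
$$W=W^*+P_0=\sum_{j=0}^JP_jf_j,\qquad T=B^{1/J},\qquad K=T^{120},\qquad N=K^2,\qquad R=1+1/K.$$
By (3.1), $T$ exceeds any fixed power of $M$, and any fixed power of $T$ is less than $\alpha$. Moreover,
$$\delta N^{2J}=\alpha^{-1}B^{-20}.$$
Thus (3.5) holds for $j\le J$ on both circles $|x|=1+1/N$ and $|x|=R$.

**Lemma 2.** *We have $|P_0|\le B^2$ on $|x|=1$ and $|W|\le e^{-K/2}$ on $|x|=R$.*

*Proof.* By (3.3), the function $(x-\alpha)W^*$ differs by a polynomial from
$$V=\sum_{j=1}^JP_j\bigl((x-\alpha)V_j+jQV_{j-1}\bigr).$$
By (3.4), we have $|V|\le\alpha B^2\delta N^{2J}=B^{-18}$ on $|x|=1+1/N$. If $w_n$ denotes the coefficient of $x^{-n}$ in $W^*$, Cauchy's inequality gives
$$|w_{n+1}-\alpha w_n|\le(1+1/N)^nB^{-18}<1,\qquad1\le n\le N.$$
The $w_n$ are integers and $w_1=0$. Therefore $w_n=0$ for $1\le n\le N+1$, and $(x-\alpha)W=O(|x|^{-N})$ at infinity.

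It follows that $-(x-\alpha)P_0$ is the polynomial part of $(x-\alpha)W^*$. It has degree at most $2s$. On $|x|=1+1/N$, we get from (3.5) that $|W^*|\le8msBM^{3J}$. Applying Cauchy's inequality to each term of the polynomial part, we obtain on the same circle
$$|P_0|\le32(2s+1)msBM^{3J}\le B^2/2,\qquad|W|\le B^2.$$
This gives the first assertion. The maximum principle, applied to $x^{\lceil N\rceil}(x-\alpha)W$, shows that on $|x|=R$ we have
$$|W|\le4B^2\Bigl(\frac{1+1/N}{R}\Bigr)^N\le12B^22^{-K}\le e^{-K/2}.\qquad\square$$

*3. Crossing the unit circle.*

Put $p_j=P_jQ^j$ for $0\le j\le J$. These integer polynomials have degree at most $2s$ and are bounded by $B^2$ on the unit circle. Let $x_0$ be a point of that circle where $|p_J|$ is maximal. Then $|p_J(x_0)|\ge1$. Set
$$x_1=Rx_0,\quad\rho=T^{-6},\quad\Delta=\{x:|x-x_1|\le\rho\},\quad\Gamma=\{x_1e^{i\theta}:|\theta|\le\rho/2\}\subset\Delta.$$

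**Lemma 3.** *There is a function $F$, holomorphic on $\Delta$, such that $|F|\le T^6$ on $\Delta$ and $|f-F|\le e^{-K/3}$ on $\Gamma$.*

*Proof.* On the disc $|x-x_0|\le1/(2s)$, each $|p_j|$ is at most three times its maximum on the unit circle. The points of $\Delta$ are within $2\rho$ of $x_0$, so Schwarz's lemma gives $|p_J|\ge1/2$ on $\Delta$. Since $|P_J|\le2sB$ there, we obtain
$$T^{-2}\le|Q|\le2M\quad\text{on }\Delta.\tag{3.7}$$
We also have $|p_j/p_J|\le6B^2=6T^{2J}$ on $\Delta$. In view of the gap (3.6), this yields
$$|p_j/p_J|\le6T^{4(J-j)}\quad\text{on }\Delta,\qquad0\le j<J.\tag{3.8}$$

Put $\Lambda=T^5$. Write the equation $\sum_{j=0}^Jp_jy^{(j)}=0$ as a system $Y'=\Omega Y$ for the vector
$$Y=\bigl(y,\ y'/\Lambda,\ \ldots,\ y^{(J-1)}/\Lambda^{J-1}\bigr).$$
We use the maximum norm on vectors. By (3.8), the operator norm of $\Omega$ is at most $\Lambda$ on $\Delta$.

Near $\Gamma$, let $g$ be defined by $Qg'/g=f$ and $g(x_1)=1$. Then $\sum p_jg^{(j)}=Wg$, so the corresponding vector $G$ satisfies
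$$G'=\Omega G+(0,\ldots,0,\Lambda^{1-J}Wg/p_J).$$
For $1\le j<J$, (3.5) and (3.7) give $|g^{(j)}(x_1)|\le4M^{3j}T^{2j}\le\Lambda^j$. Hence $|G(x_1)|=1$.

Let $Y$ be the solution of $Y'=\Omega Y$ on $\Delta$ with $Y(x_1)=G(x_1)$. Since $\Lambda\rho=1/T$, Gronwall's inequality and Lemma 2 give
$$|Y-Y(x_1)|\le1/2\ \text{ on }\Delta,\qquad|G-G(x_1)|\le1/2\ \text{ on }\Gamma.$$
Applied to $G-Y$, they then give
$$|G-Y|\le e^{-K/2},\qquad|G'-Y'|\le2\Lambda e^{-K/2}\quad\text{on }\Gamma.$$
In particular, $|y|\ge1/2$ and $|y'|\le2\Lambda$ on $\Delta$, and $|g|\ge1/2$ on $\Gamma$. The function $F=Qy'/y$ therefore satisfies $|F|\le8M\Lambda\le T^6$ on $\Delta$, and $|f-F|\le24M\Lambda e^{-K/2}\le e^{-K/3}$ on $\Gamma$. $\square$

*4. Hankel determinants.*

Put $H_k=\det(a_{i+j})_{0\le i,j\le k}$ and $k_1=\lfloor K/10\rfloor$. For a polynomial $P$, let $\ell(P)$ be the coefficient of $x^{-1}$ in $Pf$, so that $\ell(x^n)=a_n$.

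**Lemma 4.** *We have $H_k=0$ for $T^{20}\le k\le k_1$.*

*Proof.* Let $\mathcal C$ be the compact convex set obtained from the disc $|x|\le R$ by cutting off the arc $\Gamma$ along its chord. The residue theorem gives
$$\ell(P)=Q(\alpha)P(\alpha)+\frac1{2\pi i}\int_{|x|=R}P(x)f(x)\,dx.$$
On $\Gamma$ we replace $f$ by $F$, and then move this part of the path to the chord. Lemma 3 and (3.5) give
$$|\ell(P)-Q(\alpha)P(\alpha)|\le2T^6\max_{\mathcal C}|P|+e^{-K/3}\max_{|x|=R}|P|.\tag{3.9}$$

The logarithmic capacity of $\mathcal C$ is at most its perimeter divided by $2\pi$, by the mean value property for the derivative of the exterior conformal map. Hence it is at most
$$R\Bigl(1-\frac{\rho-2\sin(\rho/2)}{2\pi}\Bigr)\le R\Bigl(1-\frac{\rho^3}{200}\Bigr)\le\kappa:=\exp(-T^{-19}).$$
Kövari and Pommerenke [6, Theorem 2] proved that on a compact convex set of capacity $c>0$, the monic Faber polynomial of degree $i$ is bounded by $2c^i$. So there are monic polynomials $\Phi_i$ of degree $i$ with $|\Phi_i|\le2\kappa^i$ on $\mathcal C$. Since $\mathcal C$ contains the disc $|x|\le1/2$, we also have $|\Phi_i(x)|\le2(2|x|)^i$ for $|x|\ge1/2$.

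Let $T^{20}\le k\le k_1$. Row operations show that $H_k=\det(\ell(x^j\Phi_i))_{0\le i,j\le k}$. By (3.9),
$$\bigl|\ell(x^j\Phi_i)-Q(\alpha)\Phi_i(\alpha)\alpha^j\bigr|\le8T^6\kappa^i+4\cdot3^ie^{-K/3}\le T^7\kappa^i.$$
The matrix $(Q(\alpha)\Phi_i(\alpha)\alpha^j)$ has rank at most one, and its entries are bounded by $\alpha^{3k}$. When $H_k$ is expanded by linearity in the rows, only the terms containing at most one row of this matrix survive. Therefore
$$|H_k|\le(k+2)!\,\alpha^{3k}T^{7(k+1)}\kappa^{k(k-1)/2}\le\bigl(\alpha^4e^{-T/3}\bigr)^k<1.$$
As $H_k$ is an integer, it is zero. $\square$

*5. A rational approximant.*

Let $D\ge0$ be the least integer such that $H_k=0$ for $D\le k\le k_1$. Since $a_1\ne0$, the determinants $H_0$ and $H_1$ are not both zero. Thus $1\le D\le2T^{20}$ and $H_{D-1}\ne0$. Hence there is a primitive integer polynomial $b$ of degree $D$, with leading coefficient $b_*>0$, such that $\ell(x^nb)=0$ for $0\le n<D$.

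We now follow Kronecker. If $k\ge D$ and $\ell(x^nb)=0$ for all $n<k$, then column operations give
$$H_k=\pm H_{D-1}\bigl(\ell(x^kb)/b_*\bigr)^{k-D+1}.$$
By induction, $\ell(x^nb)=0$ for all $n\le k_1$. If $A\in\mathbf Z[x]$ denotes the polynomial part of $bf$, this means that
$$bf-A=O(|x|^{-k_1-2}).\tag{3.10}$$
The polynomials $A$ and $b$ are coprime in $\mathbf Q[x]$. Otherwise $a_0,\ldots,a_{2D-2}$ would satisfy a linear recurrence of order less than $D$, and $H_{D-1}$ would vanish.

The integers $a_0,\ldots,a_{2D}$ and the coefficients of the polynomial part of $f$ are bounded by $\alpha^{5T^{20}}$. By Cramer's rule, $b$ and $A$ have length at most $\exp(T^{41})$. Their degrees are at most $3T^{20}$.

Let $\zeta$ be a complex root of $b$, and let $P\in\mathbf Z[x]$ have degree at most $3T^{20}$ and length at most $\exp(T^{42})$. Liouville's inequality asserts that
$$P(\zeta)=0\quad\text{or}\quad|P(\zeta)|\ge L(P)^{-D}L(b)^{-\deg P}\ge\exp(-T^{63}).\tag{3.11}$$
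Put $\sigma=1+T^{-50}$.

**Lemma 5.** *The polynomial $b$ is monic. It has exactly one root $\beta$ of modulus at least $\sigma$. This root is real and simple, and it satisfies $|\beta-\alpha|\le1$ and $A(\beta)/b'(\beta)=Q(\beta)$.*

*Proof.* The first assertion is a finite form of Fatou's lemma. Suppose that a prime $p$ divides $b_*$. As $b$ is primitive, it has a root $\zeta$ in $\overline{\mathbf Q}_p$ with $|\zeta|_p>1$, and hence $|\zeta|_p\ge p^{1/D}$. The series in (3.10) have integer coefficients, so they converge at $\zeta$, and $|A(\zeta)|_p\le|\zeta|_p^{-k_1}$.

The resultant $S$ of $A$ and $b$ is a non-zero integer of the form $A_1A+A_2b$, with $A_1,A_2\in\mathbf Z[x]$ and $\deg A_1<D$. Thus $|S|_p\le|\zeta|_p^{D-k_1}$, and
$$\exp(T^{99})\le2^{k_1/D-1}\le|S|\le L(A)^DL(b)^{\deg A}\le\exp(T^{62}).$$
This is absurd, so $b$ is monic.

The function
$$\Psi=(x-\alpha)(bf-A)=bQ+(x-\alpha)(bU-A)$$
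is holomorphic in $|x|>1$ and bounded by $\exp(T^{42})$ on $|x|=R$. By (3.10) and the maximum principle,
$$|\Psi(x)|\le\exp(T^{42})(R/\sigma)^{k_1}\le\exp(-T^{69}),\qquad|x|\ge\sigma.\tag{3.12}$$
If all the roots of $b$ had modulus less than $\sigma$, we would have $|\Psi(\alpha)|=|b(\alpha)Q(\alpha)|\ge1/2$. So $b$ has a root $\beta$ with $|\beta|\ge\sigma$.

For any such root, we have $\Psi(\beta)=-(\beta-\alpha)A(\beta)$ and $A(\beta)\ne0$. By (3.11) and (3.12),
$$|\beta-\alpha|\le\exp(-T^{68}).\tag{3.13}$$
Furthermore,
$$\Psi'(\beta)=(b'Q-A)(\beta)+(\beta-\alpha)(b'U-A')(\beta).$$
Here $|\Psi'(\beta)|\le\exp(-T^{69})$ by Cauchy's inequality, and $|(b'U-A')(\beta)|\le\exp(T^{42})$. By (3.11), the integer polynomial $b'Q-A$ vanishes at $\beta$. Since $A(\beta)\ne0$, the root $\beta$ is simple and $A(\beta)/b'(\beta)=Q(\beta)$.

A second root of modulus at least $\sigma$ would also satisfy (3.13). Taylor's formula would then give $0<|b'(\beta)|\le\exp(-T^{67})$, contrary to (3.11). Hence $\beta$ is unique, and therefore real. $\square$

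It remains to show that $f=A/b$. The coefficients of $b_1=b/(x-\beta)$ may be too large for this purpose, so we pass to a multiple of $b_1$.

**Lemma 6.** *The polynomial $b_1$ has a real monic multiple $\Theta$ of degree $h=\lceil T^{43}\rceil$ whose coefficients lie in $[-4,4]$.*

*Proof.* Write $b_1=\prod(x-\zeta)$. Put $t=1-T^{-21}$ and $b_2=\prod(x-t\zeta)$. Let $\Theta$ be the product of $b_1$ and the polynomial part of $x^h/b_2$. It is real and monic of degree $h$. The roots of $b_2$ have modulus at most $1-2T^{-22}$, so for $|x|=\sigma$ we have
$$\Theta(x)=x^h\frac{b_1(x)}{b_2(x)}-\frac{b_1(x)}{2\pi i}\int_{|w|=1-T^{-22}}\frac{w^h\,dw}{b_2(w)(x-w)}.$$
For $|z|\le1$ we have $|1-z|\le\frac2{1+t}|1-tz|$. Hence the first term has modulus at most $\sigma^h(2/(1+t))^D\le3$. The second has modulus at most $3^DT^{22(D+1)}\exp(-T^{21})\le1$. Cauchy's inequality completes the proof. $\square$

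*6. Conclusion.*

Let $\ell^*(P)$ be the coefficient of $x^{-1}$ in $PA/b$, and put $a_n^*=\ell^*(x^n)$. The $a_n^*$ are integers, because $b$ is monic. By (3.10), $a_n^*=a_n$ for $n\le k_1$.

For $n\ge h$, put $\varphi_n=x^{n-h}\Theta Q$. The only possible pole of $x^{n-h}\Theta A/b$ in $\mathbf C$ is $\beta$. Lemmas 5 and 6 therefore give
$$\ell^*(x^{n-h}\Theta)=\varphi_n(\beta),\qquad\bigl|\ell(x^{n-h}\Theta)-\varphi_n(\alpha)\bigr|\le4(h+1)\delta\le\frac1{10\alpha}.\tag{3.14}$$

Suppose that $a_n\ne a_n^*$ for some $n$, and take the least such $n$. Then $n>k_1>h$. Write $\varphi=\varphi_{n-1}$. Since $\Theta$ is monic, (3.14) for $n-1$ and for $n$ yields
$$|\varphi(\alpha)-\varphi(\beta)|\le\frac1{10\alpha},\qquad|a_n-a_n^*|\le|\alpha\varphi(\alpha)-\beta\varphi(\beta)|+\frac1{10\alpha}.$$
The polynomial $\varphi$ is real and non-constant, and its roots $z$ satisfy $|z|\le M+1$. For real $x$ with $|x-\alpha|\le1$, it follows that
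$$\frac{\varphi'(x)}{\varphi(x)}=\sum_z\operatorname{Re}\frac1{x-z}\ge\frac1{2\alpha},\qquad\text{whence}\qquad0<\frac{(x\varphi)'(x)}{\varphi'(x)}\le4\alpha.$$
By Cauchy's mean value theorem,
$$|\alpha\varphi(\alpha)-\beta\varphi(\beta)|\le4\alpha|\varphi(\alpha)-\varphi(\beta)|\le2/5.$$
Thus $|a_n-a_n^*|<1$, which is impossible for distinct integers.

Consequently $f=A/b$. The only pole of $f$ in $|x|>1$ is $\alpha$, and $A$ and $b$ are coprime. So $\alpha$ is a root of the monic integer polynomial $b$, and the other roots of $b$ lie in the closed unit disc. Hence $\alpha$ is a Pisot or a Salem number. All the lower bounds imposed on $\alpha$ were absolute and effective, and Theorem 1 is proved. $\square$

## 4. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Put $\eta=\alpha^{-1-1500/\log\log\alpha}$. We have $\Vert\alpha^{n+1}-\alpha^n\Vert\le\eta$ for $n\ge n_0$, so Theorem 1 applies with $Q=x^{n_0}(x-1)$. The powers of a Salem number are dense modulo 1 by [8]. Hence $\alpha$ is a Pisot number.

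Assume now that $n_0=1$. Since $\Vert\alpha^n\Vert$ tends to $0$, the closure of the interval contains $0$ modulo 1. Thus $\Vert\alpha^n\Vert\le\eta$ for all $n\ge1$. Let $H$ be the integer nearest to $\alpha$. If $|\alpha^n-H^n|\le\eta$, then
$$|\alpha^{n+1}-H^{n+1}|\le(\alpha+H)|\alpha^n-H^n|\le3\alpha\eta<1/2,$$
and so $|\alpha^{n+1}-H^{n+1}|=\Vert\alpha^{n+1}\Vert\le\eta$. By induction, $\alpha^n-H^n$ is bounded, which forces $\alpha=H$. $\square$

*Proof of Theorem 3.* (i) Write $\xi=Q_1/Q_2$ with $Q_1,Q_2\in\mathbf Z[x]$, and let
$$P=(x-1)^{k+1}Q_2=\sum_ic_ix^i.$$
Then $\sum_ic_iq(n+i)=0$ for all $n$. With $Q=x^{n_0}(x-1)^{k+1}Q_1$, we obtain
$$\Vert Q(\alpha)\alpha^n\Vert\le L(P)\alpha^{-1-\gamma},\qquad n\ge0.$$
For large $\alpha$, Theorem 1 applies.

(ii) We may assume that $\xi(x)>0$ for large $x$. Put $\psi_n(x)=\xi(x)x^n$, and choose $n_0$ such that $\psi_{n_0}'(x)$ tends to infinity with $x$. Let $H\ge6$ be large, and put $\eta=3/(2H)$. On $[H,H+2]$ we have $\psi_{n_0}'\ge1$, and
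$$\psi_{n+1}'=x\psi_n'+\psi_n\ge H\psi_n',\qquad n\ge n_0.$$

Say that a subinterval of $[H,H+2]$ has level $n$ if $\psi_n$ maps it onto $[a-\eta,a+\eta]$ for some integer $a$. There is an interval of level $n_0$. The image under $\psi_{n+1}$ of an interval of level $n$ has length at least $2\eta H=3$. Hence every interval of level $n$ contains two disjoint intervals of level $n+1$.

The nested sequences of these intervals give uncountably many $\alpha\in[H,H+2]$ with $\Vert\xi(\alpha)\alpha^n\Vert\le\eta\le2/\alpha$ for all $n\ge n_0$. All but countably many of them are transcendental. $\square$
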